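\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,parskip}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}

\title{Bounds on Polynomial Calculus Size and Sum of Squares Total Coefficient Size for Dense Random CNFs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study algebraic refutations of random $k$-CNFs which are too dense for the size-degree tradeoff to apply. We show that over every field, polynomial calculus needs size $2^{n^{\Omega(1)}}$ for up to $n^{k-2-\epsilon}$ clauses. The tradeoff cannot go past $n^{k/2}$ clauses, and short refutations exist at $n^{k-1}$ clauses. We also show that sum of squares needs total coefficient size $2^{n^{\Omega(1)}}$ for up to $n^{k/2-\epsilon}$ clauses, where the exponent $k/2$ is optimal.
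\end{abstract}

\section{Introduction}

A random $k$-CNF with $n$ variables and $m$ clauses is obtained by drawing $m$ clauses independently and uniformly from the $2^k\binom{n}{k}$ clauses on $k$ distinct variables. Once $m\ge 2^kn$, it is unsatisfiable with high probability, so every complete proof system refutes it. Completeness does not tell us how large $m$ must be before the refutation becomes short.

This question has a long history. Va\v{s}ek Chv\'atal and Endre Szemer\'edi proved an exponential lower bound for resolution when $m=O(n)$ \cite{CS}. Paul Beame, Richard Karp, Toniann Pitassi, and Michael Saks extended this to about $n^{(k+2)/4}$ clauses. They also gave tree-like resolution refutations of size $2^{O(n/\Delta^{1/(k-2)})}n^{O(1)}$, where $\Delta=m/n$, which is polynomial when $m\ge n^{k-1}$ \cite{BKPS}. Eli Ben-Sasson, building on his work with Avi Wigderson, reached $n^{3/2-\epsilon}$ clauses for $k=3$ \cite{BW,Ben}.

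For algebraic proof systems, most of what is known concerns degree. Degree lower bounds for polynomial calculus were shown by Ben-Sasson and Russell Impagliazzo in characteristic other than $2$ \cite{BI}, and by Michael Alekhnovich and Alexander Razborov over every field \cite{AR}. For sum of squares, they were shown by Dima Grigoriev and by Grant Schoenebeck \cite{Gri,Sch} and later sharpened in \cite{KMOW}.

To pass from degree to size, one uses the tradeoff of Impagliazzo, Pavel Pudl\'ak, and Ji\v{r}\'{\i} Sgall \cite{IPS}, or its sum of squares version due to Albert Atserias and Tuomas Hakoniemi \cite{AH}. These turn a degree lower bound $d$ into a size lower bound $2^{\Omega(d^2/n)}$. With the degree bounds above, this covers about $n^{(k+2)/4}$ clauses. No better degree bound can take it past $n^{k/2}$ clauses, because at that point the refutations of \cite{BKPS} already give degree $O(\sqrt n)$ \cite{BW}. Polynomial calculus size lower bounds which avoid the tradeoff are known for some structured formulas, such as the weak rank principle over $\mathbb F_2$ \cite{GGRT}. We know of none for random $k$-CNFs with more than $n^{k/2}$ clauses.

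To bound total coefficient size, Aaron Potechin and Aaron Zhang built a dual certificate for the pigeonhole principle \cite{PZ}. It is a signed measure on assignments with two features. First, its terms cancel on any function which omits a pigeon, so on each such part it looks like a true solution. Second, on the remaining weakenings it gains a factor of $2$ from almost every pigeon, no matter which holes the weakening allows. Gains of this kind depend on the width of a monomial and not on the total number of variables, which is what the tradeoff lacks. Our sum of squares bound uses a dual certificate in the same way, and our signed measures for polynomial calculus have a similar cancellation property.

\begin{remark}
A measure which is merely small on wide monomials bounds the total coefficient size, but not the number of monomials. To bound size, we need measures which are exactly zero on the wide monomials of a given refutation. For polynomial calculus, we also need to change the measure from line to line.
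\end{remark}

\subsection{Our results}

We work with PCR, which is polynomial calculus with variables for negations \cite{ABRW}. Our main result is that random CNFs stay hard for PCR well past $n^{k/2}$ clauses when $k\ge5$.

\begin{theorem}\label{thm:random}
Let $k\ge4$ and $0<\epsilon\le k-3$. With high probability, every PCR refutation of a random $k$-CNF with $m\le n^{k-2-\epsilon}$ clauses, over any field, has size at least $2^{n^{\epsilon/(11k)}}$.
\end{theorem}

Thus the exponent of $m$ at which short PCR refutations appear is between $k-2$ and $k-1$. We do not close this last gap, and Theorem \ref{thm:random} says nothing about $k=3$.

The theorem follows from a bound in which the number of variables plays no role. Call a CNF \emph{$(r,\theta)$-sparse} if every set $A$ of at most $r$ variables contains at most $|A|/\theta$ clauses.

\begin{theorem}\label{thm:sparse}
For all $k$ and all $\theta>2$ there is an $r_0$ such that for all $r\ge r_0$, every PCR refutation of an $(r,\theta)$-sparse $k$-CNF, over any field, has size at least $2^{r^{1/11}}$.
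\end{theorem}

For the total coefficient size of sum of squares proofs, we obtain the exact exponents.

\begin{theorem}\label{thm:sos}
Let $k\ge3$, $0<\epsilon\le k/2-1$, and $0<a<2\epsilon/(k-2)$. With high probability, every sum of squares refutation of a random $k$-CNF with $m\le n^{k/2-\epsilon}$ clauses has total coefficient size at least $2^{n^a}$, regardless of its degree.
\end{theorem}

For example, random $3$-CNFs with $Cn^{1.4}$ clauses, for a large constant $C$, have short witnesses of unsatisfiability \cite{FKO} and polynomial size $\mathrm{TC}^0$-Frege refutations \cite{MT}. By Theorem \ref{thm:sos}, sum of squares needs total coefficient size $2^{n^{0.2-o(1)}}$ for them.

Several of our ingredients come from earlier work. Closures, and the use of partial satisfying assignments to compare different sets of clauses, are from \cite{AR}. The use of matchings at high density is from \cite{BG}. Treating the wide terms of a proof as extra axioms to be avoided is from Razborov's pseudo-width method \cite{Raz}. The measure in Section \ref{sec:sos} is a truncation of the one in \cite{Gri,Sch}, and a truncated signed measure was used in a similar way for cliques in \cite{dRPR}.

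\section{Size and total coefficient size}

We begin with the two proof systems. Polynomials are written in the variables $x_j$ and $\bar x_j$, and we evaluate them on $\{0,1\}^n$ with $\bar x_j=1-x_j$.

\begin{definition}
For a monomial $u$, let $V(u)$ be the set of variables which occur in $u$, plain or negated. The \emph{width} of $u$ is $|V(u)|$. For a clause $C$, let $p_C$ be the monomial which is $1$ exactly when $C$ is false.
\end{definition}

\begin{definition}
A \emph{PCR refutation} over a field $\mathbb F$ is a sequence of polynomials ending in $1$. Each line is an axiom ($p_C$, $x_j^2-x_j$, or $x_j+\bar x_j-1$), a linear combination of two earlier lines, or an earlier line times some $x_j$ or $\bar x_j$. Its \emph{size} is the total number of monomials in its lines.
\end{definition}

\begin{definition}[\cite{PZ}]
Let $T(f)$ be the sum of the absolute values of the coefficients of $f$. A \emph{sum of squares refutation} is an identity $-1=\sum_Cp_Cq_C+\sum_ig_i^2$ of real functions on $\{0,1\}^n$. Its \emph{total coefficient size} is $\sum_CT(q_C)+\sum_iT(g_i)^2$.
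\end{definition}

A \emph{signed measure} on a finite set $X$ is a function $\mu:X\to\mathbb F$, and we write $\mu(f)=\sum_\sigma\mu(\sigma)f(\sigma)$. A clause is \emph{inside} a set $A$ of variables if all of its variables are in $A$. We let $e(A)$ be the number of clauses inside $A$, and we let $\Gamma(\cC)$ be the set of variables of a set $\cC$ of clauses. An assignment to $A$ is \emph{satisfying} if it satisfies every clause inside $A$.

\subsection{Special case: random formulas}

The only property of random formulas that we need is the following standard one.

\begin{lemma}\label{lem:random}
Let $1\le\theta_0<k-1$, $\epsilon>0$, and $0<a<\epsilon/(k-1-\theta_0)$. There is a $\theta>\theta_0$ such that a random $k$-CNF with $m\le n^{k-\theta_0-\epsilon}$ clauses is $(n^a,\theta)$-sparse with high probability.
\end{lemma}

\begin{proof}
Let $1\le s\le\min(n,n^a)$ and $y=3\theta m(s/n)^k/s$. If $\theta$ is close enough to $\theta_0$, then
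\[
y\,(3n/s)^{\theta}=O\big(mn^{\theta-k}s^{k-1-\theta}\big)=O\big(n^{\theta-\theta_0-\epsilon+a(k-1-\theta_0)}\big)\le n^{-c}
\]
for some constant $c>0$. In particular, $y<1$. The probability that some set of $s$ variables contains at least $s/\theta$ clauses is then at most $(3n/s)^sy^{s/\theta}\le n^{-cs/\theta}$. The sum over $s$ is $o(1)$.
\end{proof}

Taking $\theta_0=2$ and $a=\epsilon/k$, we see that Theorem \ref{thm:sparse} implies Theorem \ref{thm:random}.

\section{Size lower bound for polynomial calculus}

In this section, we prove Theorem \ref{thm:sparse}. Fix an $(r,\theta)$-sparse $k$-CNF and write $\theta=2/(1-2\gamma)$, where $0<\gamma<1/2$. We also fix an assignment $x^*$ to all of the variables, a set $R$ of variables, and a positive integer $\nu$. These are chosen in Section \ref{sec:finish}, with $x^*$ and $R$ random.

\begin{definition}[deviations]
A \emph{deviation} of a partial assignment $\sigma$ is a variable in $R$ which $\sigma$ sets differently from $x^*$. We write $\dev(\sigma)$ for the set of deviations.
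\end{definition}

We first describe the idea. A wide monomial equals $1$ only on assignments with many deviations, so it vanishes under a measure supported on assignments with few deviations. We build signed measures which are supported on satisfying assignments and have few deviations on each of the small sets that matter. We then walk backwards through the refutation, keeping a measure which is nonzero on the current line. Each step may force a few more deviations, and we make sure that they never pile up in one monomial.

\subsection{An unsuccessful approach}

The usual way to remove wide monomials is to set the variables in $R$ to their values under $x^*$. To remove monomials of width $w$, the density $\lambda$ of $R$ must exceed $1/w$. For random formulas with $m\gg n^{k/2}$, the degree lower bound forces $w\ll\sqrt n$. Then $\lambda^km\gg1$, so this restriction falsifies some clauses.

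However, $R$ causes few conflicts inside any one small set of variables which is chosen before $R$. A signed measure can deviate where these conflicts are and cancel the deviations out on smaller sets. We now make this precise.

\subsection{Closed sets and completions}

Let $\delta_0(A)=|A|-2e(A)$ and $\delta(A)=\delta_0(A)-\gamma|A|$. Both functions are submodular, and sparsity says that $\delta(A)\ge\gamma|A|$ when $|A|\le r$.

\begin{definition}[closed sets, completions]
A set $G$ of at most $\gamma r/2$ variables is \emph{closed} if $\delta(X)\ge\delta(G)$, or equivalently
\begin{equation}\label{eq:closed}
\delta_0(X)-\delta_0(G)\ge\gamma|X\setminus G|,
\end{equation}
for all $X\supseteq G$ with $|X|\le r$. For $G\subseteq W$, a \emph{completion of $G$ in $W$} is an assignment to $W\setminus G$ which makes a literal true in every clause that is inside $W$ but not inside $G$.
\end{definition}

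Note that $\emptyset$ is closed. Also, a satisfying assignment to $G$ together with any completion of $G$ in $W$ is a satisfying assignment to $W$.

\begin{lemma}\label{lem:closure}\
\begin{enumerate}
\item The intersection of two closed sets is closed.
\item If $|A|\le\gamma^2r/2$, there is a smallest closed set $\cl(A)\supseteq A$, and $|\cl(A)|\le|A|/\gamma$.
\item If $G$ is closed, $G\subseteq W$, and $|W|\le r$, then $G$ has a completion in $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first statement, let $X\supseteq G_1\cap G_2$ with $|X|\le r$. If $|X|>r/2$, then $\delta(X)\ge\gamma r/2\ge\delta(G_1\cap G_2)$. Otherwise, submodularity gives
\[
\delta(X)\ge\delta(X\cap G_1)+\delta(X\cup G_1)-\delta(G_1)\ge\delta(X\cap G_1),
\]
and in the same way $\delta(X\cap G_1)\ge\delta(G_1\cap G_2)$.

For the second statement, let $X$ minimize $\delta$ among the supersets of $A$ of size at most $r$. Then $\gamma|X|\le\delta(X)\le|A|$, so $X$ is closed. Now intersect all closed supersets of $A$.

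For the third statement, let $\cC$ be a set of clauses inside $W$ but not inside $G$. Applying \eqref{eq:closed} to $G\cup\Gamma(\cC)$ gives $|\Gamma(\cC)\setminus G|\ge2|\cC|$. By Hall's theorem, we can match these clauses to distinct variables in $W\setminus G$ and use each variable to satisfy its clause.
\end{proof}

\begin{definition}[tame sets]
A closed set $W$ is \emph{tame} if there is a set $Z\subseteq W$ with $|Z|\le\gamma\nu$ such that each clause inside $W$ has at most one variable in $R\setminus Z$.
\end{definition}

Closed subsets of tame sets are tame. In a tame set, completions need few deviations, and these do not add up along a chain of closed sets.

\begin{lemma}\label{lem:potential}
Let $W$ be tame. For each closed $G\subseteq W$, there are a number $\Phi(G)\in[0,\nu]$, a completion $\rho_G$ of $G$ in $W$, and a set $G^+$ with $G\subseteq G^+\subseteq W$ and $|G^+\setminus G|\le\nu$ such that:
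\begin{enumerate}
\item The restriction of $\rho_G$ to $W\setminus G^+$ is a completion of $G^+$ in $W$ with no deviations.
\item For every closed $G'$ with $G\subseteq G'\subseteq W$, we have $|\dev(\rho_G)\cap G'|\le\Phi(G)-\Phi(G')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G^+$ minimize $\delta_0$ among the sets between $G\cup Z$ and $W$, and let
\[
\Phi(G)=\frac{\delta_0(G^+)-\delta_0(G)}{\gamma}.
\]
Since $\delta_0(G^+)\le\delta_0(G)+|Z|$, \eqref{eq:closed} gives $|G^+\setminus G|\le\Phi(G)\le\nu$.

On $G^+\setminus G$, let $\rho_G$ be any completion of $G$ in $G^+$. Now let $\cC$ be a set of clauses inside $W$ but not inside $G^+$. By the choice of $G^+$, we have $|\Gamma(\cC)\setminus G^+|\ge2|\cC|$. Since $Z\subseteq G^+$, at most $|\cC|$ of these variables are in $R$. By Hall's theorem, we can satisfy all such clauses using variables in $W\setminus(G^+\cup R)$. Setting the remaining variables according to $x^*$ proves the first statement.

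For the second statement, minimality, submodularity, and \eqref{eq:closed} give
\begin{align*}
\delta_0(G'^+)\le\delta_0(G^+\cup G')&\le\delta_0(G^+)+\delta_0(G')-\delta_0(G^+\cap G')\\
&\le\delta_0(G^+)+\delta_0(G')-\delta_0(G)-\gamma|(G^+\cap G')\setminus G|.
\end{align*}
Thus $|(G^+\cap G')\setminus G|\le\Phi(G)-\Phi(G')$, and all deviations of $\rho_G$ are in $G^+\setminus G$.
\end{proof}

\subsection{Constructing the dual solutions}

We will use the same linear algebra in two settings.

\begin{definition}[frames]
A \emph{frame} consists of a closed set $B$, a set $Y\subseteq R$, and a set $X_G$ of \emph{points} for each closed $G\supseteq B$. The points are given by one of two rules.
\begin{itemize}
\item Type I: $X_G$ is the set of completions of $B$ in $G$.
\item Type II: $X_G$ is the set of satisfying assignments to $G$ which extend a fixed assignment to a subset of $B$.
\end{itemize}
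The \emph{cost} of a point $\sigma$ is $c(\sigma)=|\dev(\sigma)\setminus Y|$. We write $[\sigma]$ for the indicator function of agreeing with $\sigma$.
\end{definition}

For both types, if $B\subseteq G\subseteq W$ are closed, then points of $X_W$ restrict to points of $X_G$. Moreover, a point of $X_G$ together with a completion of $G$ in $W$ is a point of $X_W$.

\begin{definition}[standard points, measures $\tau_\sigma$]
Let $\mathcal L_G$ be the span of the functions on $X_G$ which depend only on a closed set $G'$ with $B\subseteq G'\subsetneq G$. List $X_G$ in order of nonincreasing cost. A point $\sigma\in X_G$ is \emph{standard} if $[\sigma]$ is not in the span of $\mathcal L_G$ and the indicators of the earlier points.

The standard indicators form a basis for a complement of $\mathcal L_G$. For standard $\sigma$, let $\tau_\sigma$ be the signed measure on $X_G$ which annihilates $\mathcal L_G$, is $1$ at $\sigma$, and is $0$ at the other standard points of $X_G$.
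\end{definition}

The measure $\tau_\sigma$ cancels on every function which omits part of $G$. This resembles the cancellation in \cite{PZ}.

\begin{lemma}\label{lem:standard}
Fix a frame and a closed set $W\supseteq B$. Let $G,G'$ be closed sets between $B$ and $W$, and let $\sigma\in X_G$ and $\sigma'\in X_{G'}$ be standard.
\begin{enumerate}
\item Every point in the support of $\tau_\sigma$ has cost at most $c(\sigma)$.
\item For every completion $\rho$ of $G$ in $W$, the sum $\sum_\beta\tau_\sigma(\beta)\,[\sigma'](\beta\cup\rho)$ is $1$ if $\sigma'=\sigma$. If $\sigma'\ne\sigma$, it is $0$ unless $G\subsetneq G'$.
\item The indicators of the standard points of all closed sets between $B$ and $W$ form a basis for the functions on $X_W$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $c(\beta)>c(\sigma)$, then $[\beta]$ is in the span of $\mathcal L_G$ and the standard indicators of cost at least $c(\beta)$. All of these are annihilated by $\tau_\sigma$, which proves the first statement.

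For the second statement, the case $G'=G$ is the definition of $\tau_\sigma$. If $G\not\subseteq G'$, then $\beta\mapsto[\sigma'](\beta\cup\rho)$ depends only on the closed set $G\cap G'\subsetneq G$, so it is in $\mathcal L_G$.

For the third statement, the indicators span by induction on $|W|$. Given a linear dependence, choose a point $\sigma\in X_G$ in it with $G$ maximal, and choose a completion of $G$ in $W$. The second statement shows that the coefficient of $\sigma$ is zero, a contradiction.
\end{proof}

We call the representation of a function in this basis its \emph{expansion}. By uniqueness, the expansion does not change when $W$ is enlarged.

\begin{definition}[measures $\mu_{B,W}$]
Take the type I frame over $B$ with $Y=\emptyset$. The only point of $X_B$ is the empty assignment, which is standard and has indicator $1$. For closed $W\supseteq B$, let $\mu_{B,W}$ be the signed measure on $X_W$ such that $\mu_{B,W}(f)$ is the coefficient of this point in the expansion of $f$.
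\end{definition}

These measures have total mass $1$. They are consistent, meaning that $\mu_{B,W'}$ is the marginal of $\mu_{B,W}$ when $W'\subseteq W$. Their key property is as follows.

\begin{lemma}\label{lem:support}
Let $B\subseteq W$ be closed subsets of a tame set, and let $\Phi$ be given by Lemma \ref{lem:potential} for that tame set. Every $\rho$ in the support of $\mu_{B,W}$ has at most $\Phi(B)-\Phi(W)\le\nu$ deviations.
\end{lemma}

\begin{proof}
The empty point occurs in the expansion of $[\rho]$. Among the standard points $\sigma\in X_G$ in this expansion, choose one which minimizes $c(\sigma)+\Phi(G)$, breaking ties so that $G$ is maximal. Then $c(\sigma)+\Phi(G)\le\Phi(B)$. Let $\rho'$ be the restriction of $\rho_G$ to $W\setminus G$, and define $\psi(f)=\sum_\beta\tau_\sigma(\beta)f(\beta\cup\rho')$.

Suppose that $\psi([\sigma'])\neq0$ for another point $\sigma'\in X_{G'}$ in the expansion. By Lemma \ref{lem:standard}, $G\subsetneq G'$ and $\sigma'$ agrees with $\beta\cup\rho'$ for some $\beta$ of cost at most $c(\sigma)$. By Lemma \ref{lem:potential}, $c(\sigma')\le c(\sigma)+\Phi(G)-\Phi(G')$. This contradicts the choice of $\sigma$.

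Thus $\psi([\rho])$ is the coefficient of $\sigma$, which is nonzero. It follows that $\rho=\beta\cup\rho'$ for some $\beta$ in the support of $\tau_\sigma$, so
\[
c(\rho)\le c(\sigma)+\Phi(G)-\Phi(W)\le\Phi(B)-\Phi(W).\qedhere
\]
\end{proof}

\begin{definition}[dual solutions $D_\beta$]
Let $\beta$ be a satisfying assignment to a closed set $G$. If $f$ depends only on a closed set $W\supseteq G$, define
\[
D_\beta(f)=\sum_\rho\mu_{G,W}(\rho)\,f(\beta\cup\rho).
\]
By consistency and Lemma \ref{lem:closure}, this does not depend on $W$. We extend $D_\beta$ linearly to formal combinations of such monomials.
\end{definition}

Since each $\beta\cup\rho$ is satisfying, $D_\beta$ vanishes on the axioms.

\subsection{Moving between dual solutions}\label{sec:move}

Let $\cM$ be a set of monomials and let $K$ be a positive integer. A set of variables is \emph{$t$-covered} if it is contained in the union of $V(u)$ over at most $t$ monomials $u\in\cM$. A \emph{$t$-window} is the closure of such a union. In this subsection, we assume that all $(3K+3)$-windows exist and are tame. A \emph{position} is a satisfying assignment to a closed subset of a $(2K+1)$-window.

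The first lemma lets us undo a multiplication and bring new variables into the position.

\begin{lemma}\label{lem:move}
Let $\beta$ be a position with domain $G$, and let $P\subseteq G$ and $P'$ be $K$-covered. Let $z$ be either $1$ or a literal whose variable occurs in $\cM$. Let $p$ be a combination of monomials from $\cM$ with $D_\beta(zp)\ne0$. Then there is a position $\beta'$ whose domain contains $P\cup P'$ such that $\beta'$ agrees with $\beta$ on $P$,
\[
D_{\beta'}(p)\neq0,\qquad\text{and}\qquad|\dev(\beta')\setminus\dev(\beta)|\le2\nu.
\]
\end{lemma}

\begin{proof}
Use the type II frame with $B=\cl(P\cup P')$, fixed assignment $\beta|_P$, and $Y=\dev(\beta)$. For each monomial $u$ of $p$, expand $u$ on $W_u=\cl(P\cup P'\cup V(u))$, which lies in a $(2K+1)$-window. Adding these expansions with the coefficients of $p$ gives a formal combination $\tilde p$ of standard points, each belonging to a closed subset of some $W_u$.

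A functional which is given by consistent signed measures on the sets $X_W$ takes the same value on each $u$ as on its expansion. It therefore takes the same value on $p$ as on $\tilde p$. This applies to $f\mapsto D_\beta(zf)$, so some point $\sigma_0$ of $\tilde p$ has $D_\beta(z[\sigma_0])\ne0$. We may compute this value in $W=\cl(G\cup P'\cup V(z)\cup V(u))$ for a suitable $u$, and $W$ lies in a $(3K+3)$-window. Thus $\sigma_0$ agrees with $\beta\cup\rho$ for some $\rho$ in the support of $\mu_{G,W}$. By Lemma \ref{lem:support}, $c(\sigma_0)\le\nu$.

Given a point $\sigma_i\in X_{G_i}$ of $\tilde p$, let
\[
\psi_i=\sum_{\beta'}\tau_{\sigma_i}(\beta')D_{\beta'}.
\]
Then $\psi_i(p)=\psi_i(\tilde p)$ and $\psi_i([\sigma_i])=1$. If $\psi_i(p)\ne0$, we stop. Otherwise, some other point $\sigma_{i+1}\in X_{G_{i+1}}$ of $\tilde p$ has $\psi_i([\sigma_{i+1}])\ne0$. By Lemma \ref{lem:standard}, $G_i\subsetneq G_{i+1}$ and
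\[
c(\sigma_{i+1})\le c(\sigma_i)+|\dev(\rho_i)|
\]
for some $\rho_i$ in the support of $\mu_{G_i,G_{i+1}}$.

The sets $G_i$ grow, so we stop at some $\sigma_s$. The whole chain lies in the tame set $G_s$. Using the function $\Phi$ for this set, Lemma \ref{lem:support} gives
\[
c(\sigma_s)\le\nu+\sum_{i<s}\big(\Phi(G_i)-\Phi(G_{i+1})\big)\le2\nu.
\]
Since $\psi_s(p)\ne0$, some $\beta'$ in the support of $\tau_{\sigma_s}$ has $D_{\beta'}(p)\ne0$. It has cost at most $2\nu$, and it is a position because $G_s$ lies in some $W_u$.
\end{proof}

The second lemma uses inclusion-exclusion to discard deviations which are no longer needed.

\begin{lemma}\label{lem:clean}
Let $\beta$ be a position and let $p$ be a combination of monomials from $\cM$ with $D_\beta(p)\ne0$. Then there is a position $\beta'$ with the same domain such that $D_{\beta'}(p)\ne0$, $\dev(\beta')\subseteq\dev(\beta)$, and
\[
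|\dev(\beta')|\le\nu+\max_{u\in\cM}|R\cap\cl(V(u))|.
\]
\end{lemma}

\begin{proof}
Let $G$ be the domain of $\beta$, and consider $f(\alpha)=D_\alpha(p)$ as a function of the satisfying assignment $\alpha$ to $G$. The measures $\mu_{G,W}$ do not depend on $\alpha$. Thus $f=\sum_uf_u$, where $u$ ranges over the monomials of $p$ and $f_u$ depends only on $V(u)\cap G$.

Apply Lemma \ref{lem:potential} to the tame set $G$, and let $H_u=(G\cap\cl(V(u)))^+$. Let $O_u$ overwrite the values on $G\setminus H_u$ with a completion of $H_u$ which has no deviations. The map $O_u$ preserves satisfying assignments, creates no deviations, and removes all deviations outside $H_u$.

Let $O_u^*g=g\circ O_u$. Each $O_u^*$ preserves the property of depending only on a given set of variables, and $1-O_u^*$ annihilates the functions which depend only on $V(u)\cap G$. Hence the product of the operators $1-O_u^*$, taken in any fixed order, annihilates $f$. Expanding this product expresses $f(\beta)$ as a signed sum of values $f(\beta')$, where each $\beta'$ is obtained from $\beta$ by applying at least one map $O_u$. One of these values is nonzero, and for it $\dev(\beta')\subseteq\dev(\beta)\cap H_u$. Finally, $|R\cap H_u|\le|R\cap\cl(V(u))|+\nu$.
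\end{proof}

\subsection{Keeping the deviations spread out}

We now explain which variables to protect from new deviations. Let $L$ and $M$ be positive integers and let $\eta=\nu/M$. Let $\cT$ be an indexed family of fewer than $2^L$ sets of variables, which we call \emph{targets}.

\begin{definition}[heavy variables]
For a set $Y$ of variables, let $\cT_i(Y)$ consist of the targets $T$ with $|T\cap Y|\ge6\nu i$. A variable is \emph{heavy for $Y$} if for some $0\le i<L$, it belongs to more than $\eta|\cT_i(Y)|$ members of $\cT_i(Y)$.
\end{definition}

\begin{lemma}\label{lem:levels}
Let $Y_0=\emptyset,Y_1,Y_2,\ldots$ be sets of size at most $M$ with $|Y_t\setminus Y_{t-1}|\le2\nu$. Suppose that for $t\ge2$, no variable in $Y_t\setminus Y_{t-1}$ is heavy for $Y_{t-2}$. Then $|T\cap Y_t|<6\nu L$ for all targets $T$ and all $t$.
\end{lemma}

\begin{proof}
We show by induction on $i\le L$ that $|\cT_i(Y_t)|\le2^{-i}|\cT|$ for all $t$. The case $i=0$ is trivial, and the case $i=L$ is the lemma.

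Fix $t$. For $x\in Y_t$, let $s(x)$ be the last time $s\le t$ with $x\in Y_s\setminus Y_{s-1}$. Let $T\in\cT_{i+1}(Y_t)$ and sort $T\cap Y_t$ by $s(x)$. At least $2\nu$ elements come after the first $6\nu i+4\nu$, and we charge $T$ to each of them.

Suppose that $T$ is charged to $x$. At most $4\nu$ elements have time $s(x)$ or $s(x)-1$, so more than $6\nu i$ elements of $T\cap Y_t$ have time at most $s(x)-2$. These elements are in $Y_{s(x)-2}$, so $T\in\cT_i(Y_{s(x)-2})$. Since $x$ is not heavy for $Y_{s(x)-2}$, at most $\eta2^{-i}|\cT|$ targets are charged to $x$. Counting the charges,
\[
2\nu\,|\cT_{i+1}(Y_t)|\le M\eta\,2^{-i}|\cT|=\nu\,2^{-i}|\cT|.\qedhere
\]
\end{proof}

\subsection{Completing the proof}\label{sec:finish}

\begin{proof}[Proof of Theorem \ref{thm:sparse}]
Let $L=\lceil r^{1/11}\rceil$ and suppose that there is a refutation of size less than $2^L$. Set
\begin{gather*}
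K=L\lceil L^{3/2}\rceil,\qquad h=(3K+4)L,\qquad\nu=\lceil2h/\gamma\rceil,\qquad\kappa=7\nu L,\\
M=\lceil10\kappa/\gamma\rceil+\nu,\qquad\lambda=\frac{\gamma L}{60k^2\kappa},\qquad w=\lceil4\kappa/\lambda\rceil.
\end{gather*}
With constants depending on $k$ and $\gamma$, we have $\kappa=\Theta(L^{9/2})$, $\eta=\Theta(1/L)$, and $w=\Theta(L^8)$. Let $\cM$ be the set of monomials of width at most $w$ in the refutation. Since $(3K+3)w=O(L^{21/2})=o(r)$, all $(3K+3)$-windows exist when $r$ is large.

\emph{Choosing $x^*$ and $R$.} Choose $x^*$ uniformly and put each variable in $R$ independently with probability $\lambda$. We claim that with positive probability, all of the following hold.
\begin{enumerate}
\item[(a)] For each $u\in\cM$, $|R\cap\cl(V(u))|\le10\kappa/\gamma$.
\item[(b)] For each $u\in\cM$ of width exactly $w$ which is not identically zero, there is a set $T_u$ of $\kappa$ variables which are deviations of every assignment with $u=1$.
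\item[(c)] Every $(3K+3)$-window is tame.
\end{enumerate}
The count in (a) is binomial with mean at most $\lambda w/\gamma\le5\kappa/\gamma$. The number of suitable variables in (b) is binomial with mean $\lambda w/2\ge2\kappa$. By the Chernoff bound, each of these fails for a given $u$ with probability at most $\exp(-\kappa/4)=o(2^{-L})$.

For (c), a window $W$ has $|W|\le(3K+3)w/\gamma\le30K\kappa/(\gamma\lambda)$. By sparsity, at most $k^2|W|$ pairs of variables share a clause inside $W$. The probability that $R$ contains $h$ disjoint such pairs is at most
\[
\binom{k^2|W|}{h}\lambda^{2h}\le\left(\frac{3k^2|W|\lambda^2}{h}\right)^h\le\left(\frac{30k^2\kappa\lambda}{\gamma L}\right)^h=2^{-h}.
\]
If $R$ does not, take $Z$ to be the union of a maximal family of disjoint such pairs in $R$. Then $|Z|\le2h\le\gamma\nu$, so $W$ is tame. There are at most $2^{(3K+3)L}$ windows, so (c) fails with probability at most $2^{-L}$. This proves the claim. Fix such $x^*$ and $R$, and let the sets $T_u$ be the targets.

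\emph{The heavy variables for any $Y$ are $K$-covered.} For each $i<L$, at most $\kappa/\eta$ variables lie in more than an $\eta$ fraction of $\cT_i(Y)$. If we draw $\lceil L^{3/2}\rceil$ random members of $\cT_i(Y)$, the expected number of these variables which we miss is at most $(\kappa/\eta)\exp(-\eta L^{3/2})<1$. Thus some choice misses none. Taking the union over $i$ uses at most $K$ targets.

\emph{Walking through the refutation.} For a line $p$, let $p^\flat$ be the sum of its terms of width less than $w$. We construct lines $p_t$ and positions $\beta_t$ with
\[
D_{\beta_t}(p_t^\flat)\ne0,
\]
where $p_{t+1}$ comes before $p_t$ in the refutation. Write $Y_t=\dev(\beta_t)$, let $P_0=\emptyset$, and let $P_{t+1}$ be the set of heavy variables for $Y_t$. We maintain that the domain of $\beta_t$ contains $P_t$ and that $Y_0,\ldots,Y_t$ satisfy the hypotheses of Lemma \ref{lem:levels}. We start with $p_0=1$ and the empty assignment $\beta_0$.

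Given $p_t$ and $\beta_t$, we first show that $D_{\beta_t}(u)=0$ for every $u\in\cM$ of width exactly $w$. Otherwise, $u(\beta_t\cup\rho)=1$ for some $\rho$ which has at most $\nu$ deviations by Lemma \ref{lem:support}. Then $|T_u\cap Y_t|\ge\kappa-\nu\ge6\nu L$, which contradicts Lemma \ref{lem:levels}.

The line $p_t$ is not an axiom, since axioms have width less than $w$ and $D_{\beta_t}$ vanishes on them. If $p_t$ is a linear combination, then one of its premises $p$ has $D_{\beta_t}(p^\flat)\neq0$, and we set $z=1$. If $p_t=zp$ for a literal $z$, then $zp^\flat-p_t^\flat$ consists of terms of $p_t$ of width exactly $w$. In either case, $D_{\beta_t}(zp^\flat)\ne0$.

Set $p_{t+1}=p$. Apply Lemma \ref{lem:move} to $p^\flat$ with $P=P_t$ and $P'=P_{t+1}$, and then apply Lemma \ref{lem:clean}, to obtain $\beta_{t+1}$. Its domain contains $P_{t+1}$, and $|Y_{t+1}|\le M$ by (a). The set $Y_{t+1}\setminus Y_t$ has at most $2\nu$ elements. It is disjoint from $P_t$, which for $t\ge1$ is the set of heavy variables for $Y_{t-1}$. Thus the walk can always continue. This is impossible because the refutation is finite.
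\end{proof}

\section{Total coefficient size lower bound for sum of squares}\label{sec:sos}

In this section, we prove Theorem \ref{thm:sos}. Here a single signed measure suffices. As in \cite{PZ}, we gain a factor of $2$ per coordinate by passing from indicators to $\pm1$-valued functions.

Choose $a'$ with $a<a'<2\epsilon/(k-2)$ and let $r=n^{a'}$. By Lemma \ref{lem:random}, with high probability the formula is $(r,k/2+\zeta)$-sparse for some constant $\zeta>0$. Let $\ell=\lfloor r/k\rfloor$ and $d=\lfloor\zeta\ell/20\rfloor$.

For a set $\cC$ of clauses, let $\oplus\cC$ be the set of variables which occur in an odd number of them. If $|\cC|\le\ell$, then
\begin{equation}\label{eq:expand}
|\Gamma(\cC)|\ge(k/2+\zeta)|\cC|\qquad\text{and}\qquad|{\oplus\cC}|\ge2|\Gamma(\cC)|-k|\cC|\ge2\zeta|\cC|.
\end{equation}
Let $\chi_S=\prod_{x\in S}(1-2x)$. For each clause $C$, choose $b_C\in\{-1,1\}$ so that $\chi_{\Gamma(C)}=-b_C$ whenever $C$ is false.

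\begin{definition}[derivable sets]
A set $S$ is \emph{derivable} if $S=\oplus\cC$ for some $\cC$ with $|\cC|\le\ell/2$. By \eqref{eq:expand}, this $\cC$ is unique and $|\cC|\le|S|/(2\zeta)$. We let $b_S=\prod_{C\in\cC}b_C$.
\end{definition}

It follows from the bound on $|\cC|$ that
\begin{equation}\label{eq:group}
\text{if $S,S'$ are derivable and $|S|,|S'|\le10d$, then $S\triangle S'$ is derivable and $b_{S\triangle S'}=b_Sb_{S'}$.}
\end{equation}
Let $Z$ be the set of variables $x$ such that $\{x\}$ is derivable. We fix each $x\in Z$ so that $\chi_{\{x\}}=b_{\{x\}}$. This does not increase the total coefficient size. From now on, monomials involve only variables outside $Z$.

\begin{definition}[dual solution $D$]
Let $D$ be the linear map with $D(\chi_S)=b_S$ if $S$ is derivable and $|S|\le d$, and $D(\chi_S)=0$ otherwise.
\end{definition}

Clearly $D(1)=1$. We first check that $D$ behaves like a solution on narrow terms.

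\begin{lemma}\label{lem:narrow}
If $u$ is a monomial of width at most $d$ which is a multiple of a restricted axiom $p_C$, then $D(u)=0$. If $g$ has degree at most $d/2$, then $D(g^2)\ge0$.
\end{lemma}

\begin{proof}
Let $S=\Gamma(C)\setminus Z$. By \eqref{eq:group}, $S$ is derivable and $\chi_Su=-b_Su$. Since $S\subseteq V(u)$ and $|V(u)|\le d$, \eqref{eq:group} also gives $D(\chi_Su)=b_SD(u)$. Thus $D(u)=0$.

For the second statement, call two sets of size at most $d/2$ equivalent if their symmetric difference is derivable. By \eqref{eq:group}, this is an equivalence relation. Writing $g=\sum_S\hat g(S)\chi_S$ and choosing a representative $S_0$ of each class,
\[
D(g^2)=\sum_{S_0}\Big(\sum_{S\sim S_0}b_{S\triangle S_0}\,\hat g(S)\Big)^2\ge0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:wide}
Let $c=1/\max\{2,1+k/(2\zeta)\}$. Every monomial $u$ of width $w$ has $|D(u)|\le2^{-cw}$.
\end{lemma}

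\begin{proof}
Assume that $u$ is not identically zero and let $A=V(u)$. Then $u=2^{-w}\sum_{S\subseteq A}\pm\chi_S$. If $w\ge10d$, at most $2^{w/2}$ of these sets have size at most $d$, and we are done.

If $w<10d$, then by \eqref{eq:group} the derivable subsets of $A$ form a vector space over $\mathbb F_2$. Let its dimension be $w-i$, so that $|D(u)|\le2^{-i}$. By Gaussian elimination, there is a set $I\subseteq A$ of size $i$ such that each $x\in A\setminus I$ belongs to a derivable set $\oplus\cC_x\subseteq I\cup\{x\}$.

Let $\mathcal J$ be a largest set of at most $\ell$ clauses with $|\Gamma(\mathcal J)\setminus I|\le k|\mathcal J|/2$. By \eqref{eq:expand}, $|\mathcal J|\le i/\zeta\le\ell/2$. We claim that $A$ is contained in $B=I\cup\Gamma(\mathcal J)$.

Suppose that $x\in A\setminus B$ and let $\cC=\cC_x\setminus\mathcal J$. Outside $B$, the only variable which occurs an odd number of times in $\cC$ is $x$. Some variable of $B$ occurs in $\cC$, as otherwise $\oplus\cC=\{x\}$ and $x\in Z$. Counting occurrences outside $B$ gives
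\[
2|\Gamma(\cC)\setminus B|-1\le k|\cC|-1.
\]
Hence $\mathcal J\cup\cC$ contradicts the choice of $\mathcal J$, which proves the claim. Therefore $w\le i+k|\mathcal J|/2\le i(1+k/(2\zeta))$, as needed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sos}]
Consider a refutation with total coefficient size $\Sigma$. Let $g_i'$ consist of the terms of $g_i$ of width at most $d/2$. Then $g_i^2-(g_i')^2$ is a combination of monomials of width greater than $d/2$, and its coefficients have total magnitude at most $T(g_i)^2$. Applying $D$ to the refutation and using Lemmas \ref{lem:narrow} and \ref{lem:wide} gives $-1\ge-2^{-cd/2}\,\Sigma$. Since $d=\Omega(n^{a'})$, we have $\Sigma\ge2^{n^a}$ for large $n$.
\end{proof}

\begin{remark}
Both exponents in Theorem \ref{thm:sos} are optimal. With high probability, there is an identity $\frac1m\sum_Cp_C-c'=\sum_ig_i^2$ with a constant $c'>0$ and $\deg g_i\le d'$. Here $d'=O(1)$ when $m\ge n^{k/2}\log^{O(1)}n$ \cite{AOW}, and $d'=n^{2\epsilon/(k-2)}\log^{O(1)}n$ when $m=n^{k/2-\epsilon}$ and $\epsilon<k/2-1$ \cite{RRS}. Averaging over the cube gives $\sum_i\|g_i\|_2^2\le1$. Expanding in the functions $\chi_S$ and using Cauchy-Schwarz, we can write the $g_i$ so that $\sum_iT(g_i)^2\le(4n+4)^{d'}$. Dividing by $c'$ gives a refutation with total coefficient size $n^{O(d')}$.
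\end{remark}

\section{Open Problems}

For polynomial calculus, two questions remain about the bounds proved here.
\begin{enumerate}
\item Does Theorem \ref{thm:sparse} hold for all $\theta>1$? This would give PCR lower bounds up to $n^{k-1-\epsilon}$ clauses for all $k\ge3$. We need $\theta>2$ only in Lemma \ref{lem:potential}, where each clause must be able to spare one variable of $R$.
\item Can the bound $2^{r^{1/11}}$ be improved to $2^{\Omega(r)}$?
\end{enumerate}
For sum of squares, our bound depends on the magnitudes of the coefficients.
\begin{enumerate}
\item Do random $3$-CNFs with $n^{3/2-\epsilon}$ clauses require exponentially many monomials when the coefficients are arbitrary?
\item Can the measures $\mu_{B,W}$ be replaced by measures with enough positivity to answer this question for Sherali-Adams?
\end{enumerate}

\end{document}
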